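# Extreme values of L-functions in every direction, without the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_1,\dots,L_r$ be distinct Dirichlet or cuspidal $\mathrm{GL}(2)$ $L$-functions. We prove unconditionally that, for $T\le t\le 2T$, the vector $(\log L_j(\frac12+it))_j$ passes within $O(\log\log T)$ of every point of a ball of radius $c\sqrt{\log T/\log\log T}$ in $\mathbb C^r$. In particular, the error term in the zero-counting formula of a modular $L$-function is $\Omega_\pm(\sqrt{\log t/\log\log t})$. Without the Riemann hypothesis, the exponent of $\log t$ in such results had remained at $1/3$ since Selberg's work of 1946. We also prove an inequality between the maxima of $\zeta$ and of a general $L$-function off the critical line. It shows that a conjecture of Aistleitner and Pańkowski for the Selberg class follows from Montgomery's conjecture for $\zeta$ alone.

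## 1. Introduction

Write $\log_2=\log\log$ and $\mathcal V(T)=\sqrt{\log T/\log_2T}$. We define $\log L(s)$ by continuous variation along horizontal lines from $+\infty$. Then $S_L(t)=\frac1\pi\Im\log L(\frac12+it)$ is the error term in the formula for the number of zeros of $L$ up to height $t$.

Let $\mathcal F$ consist of $\zeta$, the primitive Dirichlet $L$-functions, and the $L$-functions of primitive cusp forms. The forms may be holomorphic or weight-zero Maass forms, of any level and nebentypus.

### Previous results

**The modulus.** Soundararajan's resonance method [So] gives $\max_{[T,2T]}\log|\zeta(\frac12+it)|\gg\mathcal V(T)$. Aistleitner and Pańkowski [AP] extended this to a large part of the Selberg class. Bondarenko and Seip [BS] gained a factor $\sqrt{\log\log\log T}$ on longer intervals, using positivity of the coefficients.

Heap and Li [HL] made two members of $\mathcal F$ large simultaneously. Under the generalized Riemann hypothesis they treated $r$ of them, with logarithmic size $\mathcal V(T)/\sqrt r$. Sourmelidis [Sou] recently obtained size $\mathcal V(T)/r$ unconditionally.

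**The argument.** Here zeros off the critical line are a serious obstacle. On the Riemann hypothesis (RH), Montgomery [M] proved $S_\zeta(t)=\Omega_\pm(\mathcal V(t))$, and [BS, CM] added the factor $\sqrt{\log\log\log t}$. The best result obtained without RH is Tsang's refinement [Ts] of Selberg's theorem [Se]:
$$S_\zeta(t)=\Omega_\pm\big((\log t/\log_2t)^{1/3}\big).$$
Dobner [D] bounded the frequency of such values and explained why the method stops at $1/3$. In [AP, Theorem 1.3], size $\sqrt{\log T}/\log_2T$ is reached in every direction, assuming that only $O(T^{1-\varepsilon})$ zeros lie off the line.

In November 2026 Alpöge, with Claude, released a formalized proof of RH for Dirichlet $L$-functions (see [Ba]). Extensions to certain number fields have been announced [Li]. To our knowledge RH remains open for general cusp forms, including Ramanujan's $\Delta$, non-CM elliptic curves and Maass forms of level one. We use no case of RH.

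**Off the critical line.** For fixed $\frac12<\sigma<1$, Montgomery [M] proved
$$\mathcal M^*_\zeta(T):=\max_{0\le t\le T}\log|\zeta(\sigma+it)|\gg\frac{(\log T)^{1-\sigma}}{(\log_2T)^{\sigma}},\tag{1.1}$$
and conjectured that this is the true order. For general $L$, [AP, Theorem 1.2] gives
$$\mathcal M_L(T):=\max_{T\le t\le 2T}\log|L(\sigma+it)|\gg\frac{(\log T)^{1-\sigma}}{\log_2T}.\tag{1.2}$$
Its authors conjectured that the denominator can be replaced by $(\log_2T)^\sigma$.

### New results

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $L_1,\dots,L_r\in\mathcal F$ be distinct. There are $C$ and $T_0$ such that, whenever*
$$T\ge T_0,\qquad(\log_2T)^2\le V\le c\,\mathcal V(T),\qquad z\in\mathbb C^r,\qquad\sum_j|z_j|^2\le V^2,$$
*the set of $t\in[T,2T]$ satisfying*
$$\big|\log L_j(\tfrac12+it)-z_j\big|\le C\log_2T\qquad(1\le j\le r)$$
*has measure at least*
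$$T\exp\Big(-V^2\Big/\log\frac{c\log T}{V^2\log_2T}\Big).$$

Taking $z_j=ce^{i\theta_j}\mathcal V(T)/\sqrt r$ gives the following.

**Corollary 2.** *For all large $T$ and all real $\theta_1,\dots,\theta_r$, there is $t\in[T,2T]$ with*
$$\Re\big(e^{-i\theta_j}\log L_j(\tfrac12+it)\big)\ge\frac{c}{2\sqrt r}\sqrt{\frac{\log T}{\log_2T}}\qquad(1\le j\le r).$$
*In particular $S_L(t)=\Omega_\pm\big(\sqrt{\log t/\log_2t}\big)$ for every $L\in\mathcal F$.*

For the argument of a cusp form $L$-function, this is the order that the known methods give under RH. For $\mathcal F$ and $\sigma=\frac12$, it removes the hypothesis on zeros from [AP, Theorem 1.3] and strengthens the conclusion. For the moduli, it gives unconditionally the dependence on $r$ found conditionally in [HL].

When $V=(\log T)^{o(1)}$, the measure in Theorem 1 is at least $T\exp(-(1+o(1))V^2/\log_2T)$. This is the exact Gaussian exponent suggested by Selberg's central limit theorem.

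**Theorem 3.** *Let $L(s)=\sum\lambda(n)n^{-s}$ be in the Selberg class, of any degree, with polynomial Euler product. Suppose that $\sum_{p\le x}|\lambda(p)|^2\sim\kappa x/\log x$ with $\kappa>0$. For fixed $\frac12<\sigma<1$ and all large $T$,*
$$\mathcal M_L(T)^{1-\sigma}\,\mathcal M^*_\zeta(T)^{\sigma}\gg\frac{(\log T)^{1-\sigma}}{(\log_2T)^{\sigma}}.$$

The hypotheses are exactly those of (1.2). Thus, if (1.1) is sharp for $\zeta$, the Aistleitner–Pańkowski conjecture holds for every such $L$. The inequality is unconditional, but we do not prove the conjecture unconditionally.

### The idea of Theorem 1

Selberg, Tsang and Dobner compare the set where a sum over primes is large with the set of $t$ near zeros off the line. Beyond the exponent $1/3$, the second set could be the larger one.

We show that the two events are nearly independent. We prove a zero-density estimate with respect to the resonator's own probability measure. For that measure, almost every $t$ has all nearby zeros within $O(\log_2T/\log T)$ of the critical line (Proposition 7).

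Detecting zeros with a mollifier goes back to Bohr, Landau and Selberg. Twisted mollified moments have also been used for deviations of size $\asymp\log_2T$; see [AC].

## 2. Notation and quoted results

Put $\tau=\log T$, $\ell=\log\tau$ and $\delta=10^{-3}$. Implied constants, and a constant $C$ that may change from line to line, may depend on the $L$-functions but not on $T,V,z$. We use four facts about $L(s)=\sum\lambda(n)n^{-s}\in\mathcal F$, of degree $d\in\{1,2\}$.

**(A) Euler product.** The local roots have modulus at most $p^{7/64}$ [KS], and their product has modulus at most $1$. Each therefore has modulus at most $1+|\lambda(p)|$. Write $1/L=\sum\mu_L(n)n^{-s}$ and $\log L=\sum b(n)n^{-s}$. Then $\mu_L(n)\ll n^{1/2}$, $b(p)=\lambda(p)$, and
$$\sum_{m\ge2}m|b(p^m)|p^{-m/2}\ll(1+|\lambda(p)|^2)/p.\tag{2.1}$$

**(B) Orthogonality.** Rankin–Selberg theory gives
$$\sum_{p\le x}\lambda_i(p)\overline{\lambda_j(p)}=\mathbf 1_{i=j}\frac{x}{\log x}+O\Big(\frac{x}{\log^2x}\Big);$$
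see [Sou, §4]. By partial summation, for $2\le y\le x$ and $m=1,2$,
$$\sum_{y<p\le x}\frac{\lambda_i(p)\overline{\lambda_j(p)}}p=\mathbf 1_{i=j}\log\frac{\log x}{\log y}+O\Big(\frac1{\log y}\Big),\qquad\sum_{p\le x}\frac{|\lambda(p)|^2\log^mp}{p}\ll\log^mx.\tag{2.2}$$

**(C) Shifted convolutions** [H, Theorem 1]. Let $d=2$ and $J\ge1$. Let $\psi(x,y)$ be smooth and supported in $x,y\asymp N$, with $x^iy^j\psi^{(i,j)}\ll_{i,j}J^{i+j}$. For coprime $b_1,b_2\ge1$ and $h\ne0$,
$$\sum_{b_1m-b_2n=h}\lambda(m)\overline{\lambda(n)}\psi(b_1m,b_2n)\ll_\varepsilon J^{11/10}N^{9/10+\varepsilon}.$$

**(D) Zeros** [IK, Proposition 5.7]. For $t\asymp T$ there are $O(\tau)$ zeros $\rho=\beta+i\gamma$ with $|\gamma-t|\le2$, and
$$\frac{L'}L(s)=\sum_{|\gamma-t|\le2}\frac1{s-\rho}+O(\tau)\qquad(\tfrac12\le\Re s\le2,\ |\Im s-t|\le1).\tag{2.3}$$

Fix a smooth $\Phi\ge0$ supported in $[\frac54,\frac74]$ with $\int\Phi=1$. Put
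$$\langle g\rangle=\frac1T\int g(t)\Phi(t/T)\,dt,\qquad\widehat\Phi(\xi)=\int\Phi(t)e^{-it\xi}\,dt.$$

Let the $X(p)$ be independent and uniform on the unit circle, and extend $X$ completely multiplicatively. We identify a Dirichlet polynomial $A(t)=\sum a_nn^{-it}$ with the random variable $\sum a_nX(n)$, and write $\|A\|_q$ for the $L^q$ norm of that variable. By the rapid decay of $\widehat\Phi$,
$$\langle|A|^2\rangle=(1+o(1))\|A\|_2^2\quad\text{if $A$ has length at most }T^{1/2}.\tag{2.4}$$
Since $\mathbb E\,e^{\Re(wX(p))}=I_0(|w|)\le e^{|w|^2/4}$, we also have
$$\Big\|\exp\sum_pc_pX(p)\Big\|_q\le\exp\Big(\frac q4\sum_p|c_p|^2\Big).\tag{2.5}$$

## 3. The resonator

Let $V$ and $z$ be as in Theorem 1. Put
$$k=\lceil V^2\rceil,\qquad a=\frac{\delta\tau}k,\qquad\mathcal P=\{p:\tau^4<p\le e^a\},\qquad\Delta=\log\frac a{4\ell}.$$
We choose the absolute constant $c\le\delta/(8e^2)$ so small that
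$$\ell\ge\Delta\ge\log\frac{\delta\tau}{8V^2\ell}\ge\log\frac{\delta}{8c^2}\ge61.\tag{3.1}$$

By (2.2), the Hermitian matrix $\Gamma_{ji}=\sum_{p\in\mathcal P}\lambda_j(p)\overline{\lambda_i(p)}/p$ equals $\Delta I+o(1)$. Let $y=\Gamma^{-1}z$, and define
$$\overline{f(p)}=p^{-1/2}\sum_iy_i\overline{\lambda_i(p)}\qquad(p\in\mathcal P),$$
with $f(p)=0$ for other primes. Then
$$\sum_p\frac{\lambda_j(p)\overline{f(p)}}{\sqrt p}=z_j,\qquad F:=\sum_p|f(p)|^2=\sum_j\bar y_jz_j\le\frac{V^2}{\Delta-1}\le\frac k{60}.\tag{3.2}$$
Also $f(p)\ll Vp^{-25/64}$, so $|f(p)|\le1/\tau$. Define
$$P(t)=\sum_pf(p)p^{-it},\qquad R(t)=\sum_{m=0}^k\frac{P(t)^m}{m!},\qquad d\nu(t)=\frac{|R(t)|^2\Phi(t/T)}{T\langle|R|^2\rangle}\,dt.$$
The polynomial $R$ has length at most $e^{ak}=T^\delta$, and $\nu$ is a probability measure.

**Lemma 4.** *We have $\|R-e^P\|_4\le2^{-k}$ and $\langle|R|^2\rangle\sim\|R\|_2^2\sim e^F$. If $Q(t)=\sum_{p\le T^{1/4}}q_pp^{-it}$ and $m_Q=\sum q_p\overline{f(p)}$, then*
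$$\int|Q-m_Q|^2\,d\nu\ll\sum|q_p|^2.$$

*Proof.* The multinomial theorem gives $\mathbb E|P|^{4m}\le(2m)!F^{2m}$. For $m>k\ge60F$ it follows that
$$\frac{\|P^m\|_4}{m!}\le\Big(\frac{2e^2F}m\Big)^{m/2}\le2^{-m}.$$
Summing over $m>k$ proves the first claim. The second follows from (2.4) and
$$\|e^P\|_2^2=\prod_pI_0(2|f(p)|)=\exp\Big(F+O\big(\textstyle\sum|f(p)|^4\big)\Big)=e^{F+o(1)}.$$

Under the probability density proportional to $|e^P|^2$, the $X(p)$ remain independent. They have variance at most $1$ and mean $\overline{f(p)}(1+O(\tau^{-2}))$. Hence $Q$ has variance at most $\|Q\|_2^2$ and mean $m_Q+O(\tau^{-2}\sqrt F\|Q\|_2)$. Therefore
$$\|(Q-m_Q)e^P\|_2\ll e^{F/2}\|Q\|_2.$$
By Hölder's inequality,
$$\|(Q-m_Q)(R-e^P)\|_2\ll(1+\sqrt F)\,2^{-k}\|Q\|_2\ll\|Q\|_2.$$
Now apply (2.4) to $(Q-m_Q)R$. ∎

## 4. A mollified mean value for the measure $\nu$

In this section and the next, $L$ is any one of the $L_j$.

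The resonator can change $L$ by a factor as large as $e^V$, and the mollifier must cancel this factor. For that we need cutoffs whose Mellin transforms are sharply concentrated.

Let $U$ be the sum of $k+1$ independent random variables. Of these, $k$ are uniform on $[-a,a]$, and one has a fixed smooth even density supported in $[-1,1]$. Then $|U|\le2\delta\tau$. Put
$$G(w)=\mathbb E\,e^{wU},\qquad v_Y(x)=\mathbb P(Ye^U>x)=\frac1{2\pi i}\int_{(1/\tau)}\Big(\frac Yx\Big)^wG(w)\frac{dw}w.\tag{4.1}$$
We have $v_Y(x)=1$ for $x\le YT^{-2\delta}$, and $v_Y(x)=0$ for $x\ge YT^{2\delta}$. Also $x^jv_Y^{(j)}(x)\ll_j1$.

For $0<x\le1$ and real $y$, we have $\sinh^2x\le x^2(1+x^2)$ and $\sin^2y\le y^2/(1+y^2/3)$. These give
$$\Big|\frac{\sinh(x+iy)}{x+iy}\Big|^2=\frac{\sinh^2x+\sin^2y}{x^2+y^2}\le\frac{1+x^2}{1+y^2/3}.$$
Taking $x=a/\tau=\delta/k$, we obtain
$$|G(w)|\ll g(w)^{-k/2}\quad(\Re w=1/\tau),\qquad\text{where }g(w)=1+\tfrac13a^2(\Im w)^2.\tag{4.2}$$

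With $Y=T^{3\delta}$ and $Z=T^{d/2+5\delta}$, define
$$M(s)=\sum_n\frac{\mu_L(n)v_Y(n)}{n^s},\qquad B_w(t)=\sum_n\frac{\lambda(n)v_Z(n)}{n^{1/2+w+it}}.$$
Their lengths are at most $T^{5\delta}$ and $T^{d/2+7\delta}$ respectively. For $\Re s\ge\frac12$, the sum of the absolute values of the terms of $M(s)$ is $O(T^{5\delta})$.

**Lemma 5.** *Let $\Re w=1/\tau$ and $|\Im w|\le4\tau$. If $A$ has length at most $T^{6\delta}$, then*
$$\langle|AB_w|^2\rangle=\|AB_w\|_2^2+O\big(T^{-1/20}\|A\|_2^2\big).$$

*Proof.* Expand the square. The diagonal terms give the main term. The rest is $\sum a_{b_1}\overline{a_{b_2}}E(b_1,b_2)$, where
$$E(b_1,b_2)=\sum_{b_1m\ne b_2n}\frac{\lambda(m)\overline{\lambda(n)}v_Z(m)v_Z(n)}{m^{1/2+w}n^{1/2+\bar w}}\,\widehat\Phi\Big(T\log\frac{b_1m}{b_2n}\Big).$$
In bounding $E$ we may assume that $(b_1,b_2)=1$. Insert smooth dyadic partitions in $x=b_1m$ and $y=b_2n$, and put $h=x-y$. By the decay of $\widehat\Phi$, up to an error $O(T^{-10})$ we need only keep the terms with
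$$x\asymp y\asymp N\ll T^{d/2+13\delta},\qquad1\le|h|\le NT^{\delta-1}.$$

If $d=1$ there are no such terms. If $d=2$, they have $N\ge T^{1-\delta}$ and $h\ll T^{14\delta}$. For each $h$, write the last factor as $\widehat\Phi(T\log(1+h/y))$. The weight is then $\sqrt{b_1b_2}/N$ times a function satisfying (C) with $J=T^\delta$. Thus
$$E(b_1,b_2)\ll T^{14\delta+6\delta+1.1\delta}\,T^{-(1-\delta)/10+\varepsilon}\ll T^{-1/10+22\delta}.$$
Since $(\sum|a_b|)^2\le T^{6\delta}\|A\|_2^2$, the lemma follows. ∎

**Proposition 6.** *Uniformly for real $|h|\le3\tau$,*
$$\int\big|(LM)(\tfrac12+ih+it)\big|^2\,d\nu(t)\le\tau^C.$$

*Proof.* **Step 1: reduction to $B_w$.** Let $s=\frac12+i(t+h)$, and let $L_\infty$ be the gamma factor of $L$, including the conductor. The approximate functional equation [IK, Theorem 5.3], with the even test function $e^{w^2}G(w)$, gives
$$|L(s)|\le2\Big|\sum_n\frac{\lambda(n)W_s(n)}{n^s}\Big|+O(T^{-10}),$$
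where, for any $b>0$,
$$W_s(n)=\frac1{2\pi i}\int_{(b)}\frac{L_\infty(s+w)}{L_\infty(s)}\,n^{-w}e^{w^2}G(w)\frac{dw}w.$$

By Stirling's formula, the quotient is $O(T^{db/2}e^{\pi|w|})$ for bounded $b$. Hence $W_s(n)\ll_b(T^{d/2+2\delta}/n)^b$ for each fixed $b$. Taking $b$ large, we may insert the factor $v_Z(n)$ at a cost of $O(T^{-10})$. We then take $b=1/\tau$. Writing $w_0=1/\tau+iu$, we get
$$|L(s)|\ll\tau\int_{-\tau}^\tau|B_{ih+w_0}(t)|\,|G(w_0)|\,du+T^{-10}.$$

Put $M_h(t)=M(\frac12+ih+it)$, so that $\|M_hR\|_2\ll T^{5\delta}e^{F/2}$. Apply Minkowski's inequality, Lemma 4, and Lemma 5 with $A=M_hR$. The square root of the integral in the proposition is then
$$\ll\tau+\tau e^{-F/2}\int_{-\tau}^\tau\|B_{ih+w_0}M_hR\|_2\,|G(w_0)|\,du.\tag{4.3}$$

**Step 2: cancellation in the random model.** Let $\mathbb L(w)$ be the Euler product of $L(\frac12+w)$ over $p\le T^2$, with $p^{-w}$ replaced by $X(p)p^{-w}$. By (4.1), we have the identity of random variables
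$$B_{ih+w_0}M_h=\frac1{(2\pi i)^2}\int_{(1/\tau)}\int_{(1/\tau)}\mathcal Q\,Z^{w_1}Y^{w_2}G(w_1)G(w_2)\frac{dw_1\,dw_2}{w_1w_2},\tag{4.4}$$
where $\mathcal Q=\mathbb L(ih+w_0+w_1)/\mathbb L(ih+w_2)$.

By (2.1) and (2.2), $|\mathcal Q|\le\tau^C\big|\exp\sum_{p\le T^2}c_pX(p)\big|$, where
$$c_p=\frac{\lambda(p)}{p^{1/2+ih}}\big(p^{-w_0-w_1}-p^{-w_2}\big),\qquad\sum_{p\le T^2}|c_p|^2\ll\ell.$$
So (2.5) and Lemma 4 give
$$\|\mathcal QR\|_2\le\|\mathcal Qe^P\|_2+\|\mathcal Q\|_4\|R-e^P\|_4\le\tau^C\exp\Big(\frac F2+\sum_p|f(p)c_p|\Big).\tag{4.5}$$

For $w=1/\tau+iu$ we have $|p^{-w}-1|\le(\log p)/\tau+\min(2,|u|\log p)$. Use (2.2), splitting the sum at $\log p=1/|u|$ when $a|u|>1$. This gives
$$\sum_{p\le e^a}\frac{|\lambda(p)|^2}p|p^{-w}-1|^2\ll k^{-2}+\log g(w).$$
Now $|c_p|\le|\lambda(p)|p^{-1/2}\sum_{i=0}^2|p^{-w_i}-1|$. By the Cauchy–Schwarz inequality and $F\le k$,
$$\sum_p|f(p)c_p|\le C\sqrt k\sum_{i=0}^2\Big(\frac1k+\sqrt{\log g(w_i)}\Big)\le O(1)+\frac k4\sum_{i=0}^2\log g(w_i).$$
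Hence (4.5) is at most $\tau^Ce^{F/2}\prod_ig(w_i)^{k/4}$.

Insert this bound into (4.4) and (4.3). We have $Z^{w_1}Y^{w_2}/(w_1w_2)\ll\tau^2$. By (4.2), each of the three remaining integrals is $\ll\int g(1/\tau+iu)^{-k/4}du\ll1$. This proves the proposition. ∎

## 5. Zeros and sums over primes

Put $\eta=C_1\ell/\tau$, where $C_1\ge40$ is a sufficiently large constant. Call $t$ *good* for $L$ if $L(s)\ne0$ whenever $\Re s\ge\frac12+\eta$ and $|\Im s-t|\le\tau$.

**Proposition 7.** *The good $t$ have $\nu$-measure $1-o(1)$.*

*Proof.* Let $\mathcal E(w)\in L^2(\nu)$ be the function $t\mapsto(LM)(\frac12+w+it)-1$. It is analytic in $w$ on the rectangle $0\le\Re w\le2$, $|\Im w|\le3\tau$, and has norm $O(T^2)$ there. On the left side its norm is at most $\tau^C$, by Proposition 6. On the right side it is $O(T^{-\delta})$, because $M$ and $1/L$ have the same coefficients up to $T^\delta$.

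For $|h|\le2\tau$, apply the maximum principle to $\mathcal E(w)T^{\delta w/2}e^{(w-ih)^2}$. The horizontal sides are negligible, and we obtain
$$\|\mathcal E(w)\|_{L^2(\nu)}\le\tau^CT^{-\delta\Re w/2}\qquad(0\le\Re w\le2,\ |\Im w|\le2\tau).$$

Let $I(t)$ be the area integral of $|(LM)(\frac12+w+it)-1|^2$ over $\eta/2\le\Re w\le2$, $|\Im w|\le2\tau$. If $C_1$ is large enough, then $\int I\,d\nu\le\tau^{-4}$. So $I(t)\le\tau^{-3}$ outside a set of $\nu$-measure at most $1/\tau$.

For such $t$, use the sub-mean-value inequality on discs of radius $1/\tau$. It gives $|LM-1|^2\le1/\tau$ for $\eta\le\Re w\le1$ and $|\Im w|\le\tau$. Hence $L$ has no zeros there. The Euler product excludes zeros further right. ∎

Let $m=\lceil\tau/10\rceil$, and let $U^*$ be a sum of $m$ independent variables uniform on $[1,2]$. Put $v^*(n)=\mathbb P(U^*>\log n)$. This weight is $1$ for $n\le T^{1/10}$ and $0$ for $n\ge T^{1/4}$. With $s_1=\frac12+3\eta+it$, define
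$$D(t)=\sum_p\frac{\lambda(p)v^*(p)}{p^{s_1}},\qquad D^*(t)=\eta\sum_p\frac{\lambda(p)v^*(p)\log p}{p^{s_1}}.$$

**Lemma 8.** *If $t\in[T,2T]$ is good, then*
$$\frac1\eta\int_0^\eta\big|\log L(\tfrac12+i(t+h))-D(t)\big|\,dh\ll\ell+|D^*(t)|.$$

*Proof.* This is a local form of an argument of Selberg. By (D), both $L'/L$ and $\log L$ are $O(\tau^2)$ for $\frac12+2\eta\le\Re s\le2$ and $|\Im s-t|\le\tau/2$.

The function $G^*(w)=\mathbb E\,e^{wU^*}=((e^{2w}-e^w)/w)^m$ satisfies
$$|G^*(w)|\le e^{m\Re w}\quad(\Re w\le0),\qquad|G^*(w)|\le(11/|w|)^m\quad(\Re w\le1).$$
Start from
$$\sum_n\frac{b(n)v^*(n)}{n^{s_1}}=\frac1{2\pi i}\int_{(1)}\log L(s_1+w)\,G^*(w)\frac{dw}w,$$
and move the part of the contour with $|\Im w|\le\tau/2$ to $\Re w=-\eta$. The residue at $0$ is $\log L(s_1)$. The new vertical segment contributes $O(\tau^4e^{-m\eta})=O(1)$, and the rest of the contour contributes $o(1)$. The same argument applies to $L'/L$. Removing higher prime powers by (2.1) and (2.2), we get
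$$\log L(s_1)=D(t)+O(\ell),\qquad\eta\frac{L'}L(s_1)=-D^*(t)+O(\ell).\tag{5.1}$$

Every zero with $|\gamma-t|\le2$ has $\Re(s_1-\rho)\ge2\eta$. Taking real parts in (2.3) therefore gives
$$\sum_{|\gamma-t|\le2}\frac{\eta^2}{|s_1-\rho|^2}\ll\ell+|D^*(t)|.\tag{5.2}$$

Let $s=\frac12+i(t+h)$, where $0\le h\le\eta$ and $t+h$ is not the ordinate of a zero. Integrate (2.3) from $s_1$ to $s$, first vertically and then horizontally:
$$\log L(s)=\log L(s_1)+(s-s_1)\frac{L'}L(s_1)+\sum_{|\gamma-t|\le2}\Big(\log\frac{s-\rho}{s_1-\rho}-\frac{s-s_1}{s_1-\rho}\Big)+O(\ell).$$
Here $|s-s_1|\le4\eta$.

If $|s_1-\rho|\ge8\eta$, the summand is $O(\eta^2/|s_1-\rho|^2)$. Otherwise it is $O(1+\log^+(\eta/|t+h-\gamma|))$. The mean of this over $h$ is $O(1)$, which for such a zero is again $O(\eta^2/|s_1-\rho|^2)$. Now apply (5.1) and (5.2). ∎

## 6. Proof of Theorem 1

Let $D_j$ and $D_j^*$ be the polynomials attached to $L_j$. We have $v^*=1$ on $\mathcal P$, and $\eta a\sqrt F\ll\ell/\sqrt k\ll1$. So (3.2), (2.2) and the Cauchy–Schwarz inequality give, in the notation of Lemma 4,
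$$m_{D_j}=z_j+O(1),\qquad m_{D_j^*}\ll1,\qquad m_P=F.$$
Also $\|D_j\|_2^2\ll\ell$, $\|D_j^*\|_2^2\ll\ell^2$ and $\|P\|_2^2=F$.

By Lemma 4, Chebyshev's inequality and Proposition 7, there is a set $\mathcal G\subset[\frac54T,\frac74T]$ with $\nu(\mathcal G)\ge\frac12$ whose points are good for every $L_j$ and satisfy
$$|D_j(t)-z_j|+|D_j^*(t)|\ll\ell\quad(1\le j\le r),\qquad|P(t)-F|\ll\sqrt F.$$
On $\mathcal G$ we have $|R|^2\le e^{2|P|}\le e^{2F+O(\sqrt F)}$. Since $\langle|R|^2\rangle\sim e^F$, it follows that
$$\operatorname{meas}\mathcal G\gg Te^{-F-O(\sqrt F)}.$$

Let $\mathcal A$ be the set in Theorem 1, with $C$ sufficiently large. By Lemma 8 and Markov's inequality, for each $t\in\mathcal G$ at least half of the $h\in[0,\eta]$ satisfy $t+h\in\mathcal A$. Fubini's theorem gives $\operatorname{meas}\mathcal A\ge\frac12\operatorname{meas}\mathcal G$.

Finally, put $F_0=V^2/(\Delta-1)$, so that $F\le F_0$. Since $V\ge\ell^2$ and $\Delta\le\ell$, we have $1+\sqrt{F_0}=o(F_0/\Delta)$. Hence
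$$\operatorname{meas}\mathcal A\ge T\exp\big(-V^2/(\Delta-2)\big).$$
By (3.1) and $c\le\delta/(8e^2)$, we have $\Delta-2\ge\log(c\tau/(V^2\ell))>0$. This proves Theorem 1. ∎

## 7. Proof of Theorem 3

This section is independent of Sections 3–6. We keep only the notation $\tau$, $\ell$, $\Phi$ and $\langle\cdot\rangle$. Constants may now depend on $\sigma$. Write $\mathcal M=\mathcal M_\zeta^*(T)$ and put
$$x=(K\mathcal M\ell)^{1/(1-\sigma)},$$
where $K$ is a large constant. By (1.1) and the trivial bound $\mathcal M\ll\tau$, for large $T$ we have $x\gg K\tau\ell$ and $\log x\asymp\ell$, with constants independent of $K$. It suffices to prove
$$\mathcal M_L(T)\gg\tau x^{-\sigma}.\tag{7.1}$$

The polynomial Euler product and the Ramanujan axiom imply that $\lambda(p)$ is bounded (see [AP, §1]). Hence the set $\mathcal P$ of primes in $(x,2x]$ with $|\lambda(p)|^2\ge\kappa/2$ has size $\asymp x/\ell$. For $u\in\{0,\pm1\}^{\mathcal P}$, write $\xi_u=\sum u_p\log p$ and $|u|=\sum|u_p|$.

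Unique factorization alone gives the next lemma with $|\mathcal I|\asymp\tau/\ell$. The gain of a factor $\ell$ is the point. We adapt the random selection argument from Pisier's work on Sidon sets [P].

**Lemma 9.** *If $K$ is large enough, there is $\mathcal I\subset\mathcal P$ with $\tau\ll|\mathcal I|\le\tau$ such that $|\xi_u|>T^{-2/3}$ for every nonzero $u$ supported in $\mathcal I$.*

*Proof.* Put
$$\omega(p)=(x/p)^\sigma e^{-\frac12\log^2(p/x)},\qquad W(t)=\sum_p\omega(p)\cos(t\log p).$$
Then $\omega\ge\frac13$ on $\mathcal P$, and $W(t)\ll x/\ell$ for all $t$.

We use Selberg's convolution formula [Ts, Lemma 5] with the nonnegative kernel $\mathcal K(v)=(2\pi)^{-1/2}e^{-v^2/2}(2+2\cos(v\log x))$. It states that
$$\begin{aligned}\int\log\zeta(\sigma+i(t+v))\mathcal K(v)\,dv={}&\sum_{n\ge2}\frac{\Lambda(n)\widehat{\mathcal K}(\log n)}{n^{\sigma+it}\log n}+2\pi\sum_{\beta>\sigma}\int_0^{\beta-\sigma}\mathcal K(\gamma-t-i\alpha)\,d\alpha\\&+O\Big(\max_{\sigma-2\le y\le0}|\mathcal K(t+iy)|\Big).\end{aligned}$$

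Suppose that $\tau\le|t|\le\sqrt T$, and that no zero of $\zeta$ has $\beta>\sigma$ and $|\gamma-t|\le\tau$. Then the last two terms are $O(1)$. The first sum has real part $x^{-\sigma}W(t)+O(1)$. The left side has real part at most $4\mathcal M+O(1)$. Hence
$$W(t)\le5x^\sigma\mathcal M.\tag{7.2}$$
The classical estimate $N(\sigma,T)\ll T^{3/2-\sigma}\log^5T$ [Ti, Theorem 9.19(A)] shows that (7.2) holds on $[-\sqrt T,\sqrt T]$ outside a set of measure at most $T^{1/2-\varepsilon_0}$, where $\varepsilon_0=(\sigma-\frac12)/4$.

Let $D=c_2\tau$ with $c_2\le\frac12$ a small constant, and put $q=D/|\mathcal P|$. For large $K$ we have $q\le1$. Consider
$$e^{20qW(t)}=\prod_p\exp\big(10q\,\omega(p)(p^{it}+p^{-it})\big).$$
Its expansion is absolutely convergent and has nonnegative coefficients. The coefficient of $e^{it\xi_u}$ is at least $(eq)^{|u|}$.

Integrate against $T^{-1/2}(1-|t|/\sqrt T)_+$. The Fourier transform of this weight is nonnegative, and is at least $\frac12$ on $|\xi|\le T^{-1/2}$. Since $qx^\sigma\mathcal M\ll D/K$, we obtain
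$$\sum_{|\xi_u|\le T^{-1/2}}(eq)^{|u|}\le2e^{O(D/K)}+2T^{-\varepsilon_0}e^{O(D)}\le4e^{D/8},$$
on taking $c_2$ small and $K$ large.

Select each prime of $\mathcal P$ independently with probability $q$. Consider the vectors $u$ supported on the selected set with $|u|\ge D/4$ and $|\xi_u|\le T^{-1/2}$. Their expected number is at most $e^{-D/4}\cdot4e^{D/8}=o(1)$. So there is a set $\mathcal I_0$ with $D/2\le|\mathcal I_0|\le2D$ that supports no such vector.

In $\mathcal I_0$, take a maximal family of disjointly supported nonzero vectors $u$ with $|\xi_u|\le T^{-2/3}$. Their sum $u'$ satisfies $|\xi_{u'}|\le2DT^{-2/3}\le T^{-1/2}$, so $|u'|<D/4$. By maximality, $\mathcal I=\mathcal I_0\setminus\operatorname{supp}u'$ has the required properties. ∎

From now on $u$ is supported in $\mathcal I$. We claim that, uniformly for real $y$,
$$\sum_{|\xi_u-y|\le T^{-0.9}}2^{-|u|}\ll1.\tag{7.3}$$
Indeed, let $\Pi_0(t)=\prod_{p\in\mathcal I}(1+\cos(t\log p))\ge0$, and let $t$ be a centred Gaussian variable of variance $T^{1.8}$. Then
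$$\sum_u2^{-|u|}e^{-T^{1.8}(\xi_u-y)^2/2}=\mathbb E\big(\Pi_0(t)e^{-ity}\big)\le\mathbb E\,\Pi_0(t)=1+o(1),$$
where the last step uses Lemma 9. This proves (7.3).

Let $\theta_p=\arg\lambda(p)$. Our resonator is the Riesz product
$$\Pi(t)=\prod_{p\in\mathcal I}\big(1+\tfrac12\cos(t\log p-\theta_p)\big)=\sum_u4^{-|u|}e^{-i\sum u_p\theta_p}e^{it\xi_u}.$$
It is positive, and $\sum_u4^{-|u|}\le T$. By Lemma 9, $\langle\Pi\rangle=1+o(1)$.

Put $H=\sqrt\tau/\ell$, $\phi(n)=e^{-(\log n)^2/H^2}$, and
$$B(t)=\sum_n\frac{\lambda(n)\phi(n)}{n^{\sigma+it}}=\frac H{2i\sqrt\pi}\int_{(1)}L(\sigma+it+w)e^{H^2w^2/4}\,dw.$$
Move the contour to $\Re w=0$. For $t\in[\frac54T,\frac74T]$, the possible pole and the range $|\Im w|>T/4$ are negligible. Thus
$$|B(t)|\le e^{\mathcal M_L(T)}+o(1).\tag{7.4}$$
Since $n\phi(n)\le e^{H^2/4}$, we also have $\sum|\lambda(n)|\phi(n)n^{-\sigma}\ll e^{H^2/4}$.

Now expand
$$\langle B\Pi\rangle=\sum_n\sum_u\frac{\lambda(n)\phi(n)}{n^\sigma}\,4^{-|u|}e^{-i\sum u_p\theta_p}\,\widehat\Phi\big(T(\log n-\xi_u)\big).$$
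There are three kinds of terms.

*Terms with $|\log n-\xi_u|>T^{-0.9}$.* These total $o(1)$, by the decay of $\widehat\Phi$.

*Terms with $0<|\log n-\xi_u|\le T^{-0.9}$.* Write $e^{\xi_u}=q_1/q_2$ in lowest terms. Then $|\log(nq_2/q_1)|\ge1/(2q_1)$. This forces $q_1\ge T^{0.9}/2$, and hence $|u|\ge c_3\tau/\ell$ for some $c_3>0$. By (7.3), these terms total
$$\ll e^{H^2/4}\,2^{-c_3\tau/\ell}=o(1).$$

*Terms with $\log n=\xi_u$.* Put $\pi_p=|\lambda(p)|/(4p^\sigma)$. These terms sum to
$$\prod_{p\in\mathcal I}(1+\pi_p)\cdot\mathbb E\,\phi(\mathbf n),$$
where the random squarefree integer $\mathbf n$ contains each $p\in\mathcal I$ independently with probability $\pi_p/(1+\pi_p)$. Since $\sigma>\frac12$, we have $\mathbb E\log\mathbf n\ll\tau^{1-\sigma}\ell=o(H)$. So $\mathbb E\,\phi(\mathbf n)=1-o(1)$.

Combining these estimates with (7.4) gives
$$\mathcal M_L(T)\ge\sum_{p\in\mathcal I}\log(1+\pi_p)-o(1).$$
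The sum is $\gg\tau x^{-\sigma}$, and $\mathcal M_L(T)\to\infty$ by (1.2). This proves (7.1), and with it Theorem 3. ∎

## References

- [AC] L.-P. Arguin, N. Creighton, *Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line*, arXiv:2603.01711.
- [AP] C. Aistleitner, Ł. Pańkowski, *Large values of L-functions from the Selberg class*, J. Math. Anal. Appl. 446 (2017).
- [Ba] W. D. Banks, *The Alpöge–Claude proof of the Riemann hypothesis*, arXiv:2612.09198.
- [BS] A. Bondarenko, K. Seip, *Large greatest common divisor sums and extreme values of the Riemann zeta function*, Duke Math. J. 166 (2017); *Extreme values of the Riemann zeta function and its argument*, arXiv:1704.06158.
- [CM] A. Chirre, K. Mahatab, *Large oscillations of the argument of the Riemann zeta-function*, arXiv:1904.11051.
- [D] A. Dobner, *Large deviations of the argument of the Riemann zeta function*, Mathematika 70 (2024); arXiv:2101.01747.
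- [H] G. Harcos, *An additive problem in the Fourier coefficients of cusp forms*, Math. Ann. 326 (2003); arXiv:math/0101096.
- [HL] W. Heap, J. Li, *Simultaneous extreme values of zeta and L-functions*, arXiv:2306.07777.
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [KS] H. Kim, P. Sarnak, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003).
- [Li] B. Liu, *On the Extended Riemann Hypothesis for totally real and CM fields*, arXiv:2612.00545.
- [M] H. L. Montgomery, *Extreme values of the Riemann zeta function*, Comment. Math. Helv. 52 (1977).
- [P] G. Pisier, *Arithmetic characterizations of Sidon sets*, Bull. Amer. Math. Soc. 8 (1983).
- [Se] A. Selberg, *Contributions to the theory of the Riemann zeta-function*, Arch. Math. Naturvid. 48 (1946).
- [So] K. Soundararajan, *Extreme values of zeta and L-functions*, Math. Ann. 342 (2008).
- [Sou] A. Sourmelidis, *Joint extreme values of L-functions on and off the critical line*, arXiv:2605.03665.
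- [Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.
- [Ts] K.-M. Tsang, *Some Ω-theorems for the Riemann zeta-function*, Acta Arith. 46 (1986).
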